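\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\scr}{\mathrm{sc}}
\newcommand{\Rr}{R_{\mathrm{rand}}}

\begin{document}

\title{Algebraic Geometry Codes Beat the Random Coding Bound\\ for List Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tsfasman, Vl\u{a}du\c{t} and Zink showed that algebraic geometry (AG) codes can have a higher rate than random codes of the same minimum distance. For list decoding with a fixed radius and a fixed list size $L\ge2$, the best known rate over large alphabets has remained the random coding bound. AG codes have only been shown to approach it.

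We prove that the random coding bound is not tight for any list size. For $L=2$ and every radius below $2/3$, and for every $L\ge3$ and every radius in $[1-\frac1L,1-\frac1{L+1})$, we construct linear codes over all sufficiently large non-prime fields $\F_q$ whose rate exceeds the bound by $\Omega(1/\log^2q)$. These codes are exponentially larger than those given by random coding with expurgation, and their rate lies strictly above the list decoding threshold of random linear codes. Nonlinear codes with the same property exist over every sufficiently large alphabet.

The codes evaluate vectors of functions on a curve. Multiplying a list of codewords by a function preserves its local linear constraints while moving the places where all its members agree. This merges exponentially many events that a random code has to avoid separately.
\end{abstract}

\section{Introduction}

Random codes are the standard against which constructions of error-correcting codes are measured. In unique decoding they give the Gilbert--Varshamov (GV) bound. The celebrated theorem of Tsfasman, Vl\u{a}du\c{t} and Zink~\cite{TVZ} says that algebraic geometry (AG) codes exceed this bound over large alphabets of square size. Algebraic structure can therefore do better than chance.

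We ask whether the same is true in list decoding. A length $n$ code is \emph{$(\rho,L)$ list decodable} if no Hamming ball of radius $\rho n$ contains more than $L$ codewords. Recent work shows that AG codes are almost as good as random linear codes for this task, with a loss that shrinks as the alphabet grows~\cite{BDGZ,YZ}. In this paper we show that, for every list size, suitable AG codes are strictly better than random codes over the same alphabet.

\subsection{Background on Random Codes and AG Codes}

Fix $L$ and $0<\rho<L/(L+1)$. The generalized Singleton bound~\cite{ST} limits the asymptotic rate of a $(\rho,L)$ list decodable code to $1-\frac{L+1}{L}\rho$. Random coding with expurgation, analyzed by Blinovsky~\cite{Bli86,Bli05} and by Resch, Yuan and Zhang~\cite{RYZ}, achieves
\begin{equation}\label{eq:intro}
\Rr(q,\rho,L)=1-\frac{L+1}{L}\rho-\frac{H}{L\ln q}+O(1/q)
\end{equation}
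over an alphabet of size $q$, where $H=H(\rho,L)>0$ is an explicit entropy.

For $L=1$ this is the GV bound, and AG codes replace the term of order $1/\ln q$ by a negative power of $q$~\cite{TVZ,BBGS}. For $L\ge2$ nothing so strong is possible. Alrabiah, Guruswami and Li~\cite{AGL} proved that every code falls short of the generalized Singleton bound by $\Omega(1/\log q)$. Nor does the large distance of AG codes help directly: combined with the Johnson bound, it gives a rate that stays a constant below~\eqref{eq:intro} as $q\to\infty$.

To our knowledge, no rate above $\Rr$ was known for any fixed $L\ge2$, fixed $\rho$ and large $q$. Even for $L=1$, refinements of the random construction have so far gained only polynomial factors in the code size (see~\cite{YZgv,Sag} for linear codes), and such factors do not change the rate.

\subsection{Local Coordinate-Wise Linear Properties}

A linear code fails to be list decodable when it contains a few distinct codewords that obey prescribed linear constraints at each coordinate. Mosheiff et al.~\cite{MRRSW} showed that local properties have sharp threshold rates for random linear codes. Levi, Mosheiff and Shagrithaya~\cite{LMS} formulated the large alphabet theory in terms of local coordinate-wise linear (LCL) properties and transferred the thresholds to random Reed--Solomon codes; see also~\cite{GGSW}.

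The starting point of this paper is the theorem of Yuan and Zhu~\cite{YZ} that random one-point AG codes have the LCL thresholds of random linear codes, up to a slack in the rate. For list decoding their failure bound requires a slack of order at least $1/\log q$. This is the order of the correction term in~\eqref{eq:intro}, so the theorem does not decide which of the two families is better over a given alphabet.

\subsection{Our Contributions}

\paragraph{Informal theorem (Theorem~\ref{thm:main}).}
Let $L=2$ and $0<\rho<\frac23$, or let $L\ge3$ and $\frac{L-1}{L}\le\rho<\frac{L}{L+1}$. There is a constant $c>0$ such that, over every sufficiently large non-prime field $\F_q$, there are arbitrarily long linear $(\rho,L)$ list decodable codes of rate at least
\[
\Rr(q,\rho,L)+\frac{c}{\ln^2q}.
\]
The codes are even average weight list decodable. They are larger than the codes of~\eqref{eq:intro} by a factor $e^{cn/\ln q}$.

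\paragraph{Scope.}
The theorem covers every list size, but for $L\ge3$ it covers only an interval of radii. The gain is of lower order than the correction term in~\eqref{eq:intro}, and the required alphabet is very large. The construction is randomized, and we give no efficient decoder.

\paragraph{Technical overview.}
A message is a vector of $r$ functions from a one-point Riemann--Roch space, where $r$ depends only on $L$. At most places we output one random linear combination of the $r$ values. At $m$ \emph{special} places we output all $r$ values. Codes from vector bundles were studied in~\cite{Sav}, and random inner maps go back to Thommesen~\cite{Tho}. A list of $L+1$ messages is described by an $r\times L$ matrix $M$ of differences. We separate two cases according to the rank of $M$ over the function field.

\emph{Independent lists.}
Suppose that $M$ has rank $L$. The random linear combinations then make a first moment computation as accurate as it is for a random code (Lemma~\ref{lem:moment-special}). This computation is a sum over agreement patterns. Patterns in which the whole list agrees on a positive fraction of the special blocks dominate the sum, and the choice of those blocks contributes to the entropy $H$.

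In our code this choice costs almost nothing. The matrix $M$ vanishes at the places in question, and by Riemann's theorem we can remove those zeros by multiplying $M$ by a single function. All other agreements survive, because local constraints are linear subspaces. Only the number of removed zeros has to be recorded, not their positions, which saves a factor $e^{\Omega(m)}$. The use of linear equivalence to shorten a union bound is familiar from minimum distance arguments~\cite{Vla,Xing}.

\emph{Dependent lists.}
If $M$ has smaller rank, the first moment for the whole list is too weak. We split the list into layers, following an idea of Chen and Zhang~\cite{CZ}, and bound the agreements within and between layers separately. A single layering is not accurate enough at the scale $1/\ln q$. Averaging over $L+1$ layerings shows that dependent lists have strictly less entropy than independent ones (Lemma~\ref{lem:layers}). This is the only step that restricts the radius. The resulting margin lets us concede all the special coordinates to a dependent list, provided that $m$ is a small multiple of $n/\ln q$.

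\paragraph{Consequences.}
Our codes lie strictly above the list decoding threshold of random linear codes. Restricting the alphabet gives nonlinear codes above $\Rr$ for all sufficiently large integers $q$. Finally, the intervals $[\frac{L-1}L,\frac L{L+1})$ with $L\ge2$ partition $[\frac12,1)$. So at \emph{every} radius $\rho\ge\frac12$, random coding is suboptimal for the smallest list size that permits a positive rate. For $\rho<\frac12$ that list size is one, and the corresponding statement is the theorem of~\cite{TVZ}. See Section~\ref{subsec:consequences}.

\section{Preliminaries}

\subsection{General notation}\label{subsec:notation}

Throughout, $L\ge2$ and $0<\rho<L/(L+1)$ are fixed, and
\[
\xi:=L-(L+1)\rho\in(0,L).
\]
Implied constants depend only on $\rho$ and $L$ unless marked otherwise. We take $q$ large in terms of $\rho$ and $L$, and then $n$ large in terms of $q$.

A \emph{pattern} on $\{0,\dots,\ell\}$ is either the empty set or a subset with at least two elements. Let $\cS_\ell$ be the set of patterns, and put $s(S):=\max\{|S|-1,0\}$. Define
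\[
Z_\ell(t):=\sum_{S\in\cS_\ell}t^{s(S)}=1+\sum_{j=1}^{\ell}\binom{\ell+1}{j+1}t^j .
\]
Since $0<\xi<L$, the function $Z_L(t)t^{-\xi}$ has a unique minimizer $\theta>0$. We abbreviate $Z_\ell:=Z_\ell(\theta)$ and set
\begin{equation}\label{eq:R0}
H:=\ln Z_L-\xi\ln\theta,\qquad R_0(q):=\frac1L\Bigl(\xi-\frac H{\ln q}\Bigr).
\end{equation}
Under the distribution $\mu(S):=\theta^{s(S)}/Z_L$ on $\cS_L$, the mean of $s(S)$ is $\xi$, because the derivative vanishes at $\theta$. Hence $H$ is the entropy of $\mu$ in nats. We assume $q\theta\ge1$ and $\theta^L\le q$.

\subsection{Function fields and random AG codes of higher rank}

Let $F/\F_q$ be a function field of genus $\g$. We write $\cL(G)$ for the Riemann--Roch space of a divisor $G$, and $\cO_P$ for the local ring at a place $P$. We have $\dim\cL(G)\ge\deg G+1-\g$, with equality if $\deg G\ge2\g-1$. Also $\dim\cL(G)\le\deg G+1$ if $\deg G\ge0$.

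\begin{defn}\label{def:code}
Let $P_\infty,P_1,\dots,P_{n_0},Q_1,\dots,Q_m$ be distinct rational places, let $r,k\ge1$, and put $n=n_0+rm$. Choose $\lambda_1,\dots,\lambda_{n_0}\in\F_q^r$ independently and uniformly. The \emph{random rank $r$ AG code} is the image of the linear map
\[
\cL(kP_\infty)^r\to\F_q^n,\qquad
f\mapsto\bigl(\lambda_1^{\top}f(P_1),\dots,\lambda_{n_0}^{\top}f(P_{n_0}),\,f(Q_1),\dots,f(Q_m)\bigr).
\]
The first $n_0$ coordinates are \emph{ordinary}. The others form $m$ \emph{special blocks} of size $r$.
\end{defn}

The case $r=1$, $n_0=0$ is a one-point AG code. Put $K:=r(k+1)$. The message space has dimension between $K-r\g$ and $K$.

\begin{lemma}[\cite{Iha,TVZ,BBGS}]\label{lem:towers}
If $q$ is a prime power but not a prime, then there are function fields over $\F_q$ with $\g\to\infty$ and at least $(q^{1/3}-1-o(1))\g$ rational places.
\end{lemma}

Indeed, the cited papers give the limiting ratio $\sqrt q-1$ when $q$ is a square, and a ratio of at least $p^a-1$ when $q=p^{2a+1}$ with $a\ge1$.

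\subsection{Average Weight List-Decodability}

A code is \emph{$(\rho,L)$ average weight list decodable} if no $L+1$ distinct codewords have average distance at most $\rho n$ from a common word. This implies $(\rho,L)$ list decodability.

A \emph{level set} of a tuple of symbols $z=(z_0,\dots,z_\ell)$ is a nonempty set of the form $\{a:z_a=x\}$. Let $\scr(z)$ be the size of a largest level set, minus one. The \emph{score} of a list of words is the sum of $\scr$ over the coordinates. The least total distance from $L+1$ words to a common word is $Ln$ minus their score. Therefore a code is $(\rho,L)$ average weight list decodable if and only if every $L+1$ distinct codewords have score less than $\xi n$.

Over a field, $\scr$ is invariant under translation. We accordingly regard a vector $z=(z_1,\dots,z_\ell)$ as a tuple indexed by $\{0,\dots,\ell\}$, with $z_0:=0$. A union bound over patterns gives, for $u\ge1$ and uniformly random $z$,
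\begin{equation}\label{eq:mgf}
\E\,u^{\scr(z)}\le Z_\ell(u/q).
\end{equation}

\section{List Decoding of Random Codes}

Choose $q^{Rn}$ words independently and uniformly. For any $u\ge1$, the expected number of $(L+1)$-tuples of score at least $\xi n$ is at most $q^{(L+1)Rn}(u^{-\xi}\,\E u^{\scr(z)})^n$. Deleting one word from each such tuple shows that all rates below
\[
\Rr(q,\rho,L):=\frac1L\sup_{u\ge1}\ \log_q\frac{u^{\xi}}{\E\,u^{\scr(z)}}
\]
are achievable, where $z$ is a uniform $(L+1)$-tuple of symbols. This is the random coding bound of~\cite{Bli86,Bli05,RYZ}.

\begin{prop}\label{prop:rand}
$\Rr(q,\rho,L)=R_0(q)+O(1/q)$.
\end{prop}

\begin{proof}
The probability that the coincidences in $z$ are exactly those given by a pattern $S$ is at least $q^{-s(S)}(1-L^2/q)$. Together with~\eqref{eq:mgf}, this gives
\[
(1-L^2/q)\,Z_L(u/q)\le\E\,u^{\scr(z)}\le Z_L(u/q).
\]
The ratio $u^\xi/Z_L(u/q)$ is maximized at $u=q\theta$, where it equals $q^{LR_0(q)}$.
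\end{proof}

Random linear codes do no better. We use the threshold theorem of~\cite{MRRSW} in the following form, where $H_q$ denotes entropy in base $q$. Let $\tau$ be a distribution of full support on $\F_q^L$. Suppose that
\begin{equation}\label{eq:MRRSW}
R>1-\frac{H_q(A\tau)}{\operatorname{rank}A}\qquad\text{for every nonzero linear map $A$ on $\F_q^L$.}
\end{equation}
Then, with probability tending to one, a random linear code of rate $R$ contains the columns of an $n\times L$ matrix whose empirical row distribution tends to $\tau$.

\begin{prop}\label{prop:RLC}
There is a constant $C$ such that, for all large prime powers $q$, a random linear code of rate at least $R_0(q)+C/q$ is not $(\rho,L)$ list decodable, with probability tending to one.
\end{prop}

\begin{proof}
For a pattern $S$, let $\Lambda_S$ be the span of the linear forms $z_a-z_b$ with $a,b\in S$. Draw $S$ from $\mu$, and then draw $z\in\F_q^L$ uniformly from the vectors that are constant on $S$. Let $\tau$ be the law of $z$.

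The vector $z$ reveals $S$ with probability $1-O(1/q)$. By Fano's inequality, $H_q(\tau)=L-\xi+H/\ln q-O(1/q)$. So for $A$ of rank $L$, the right side of~\eqref{eq:MRRSW} is $R_0(q)+O(1/q)$.

Now let the rows of $A$ span a space $W$ of forms with dimension $1\le w<L$. Conditioning on $S$ gives $H_q(A\tau)\ge w-\E\dim(W\cap\Lambda_S)$. Let $\phi(j)$ be the mean of $\dim(W\cap\Lambda_S)$ over subsets $S$ of size $j+1$. The dimension of $\Lambda_S$ modulo $W$ is submodular on nonempty sets, so its mean is concave in $j$. Thus $\phi$ is convex, with $\phi(0)=0$ and $\phi(L)=w$, and so $\phi(j)\le jw/L$. At most $\binom{w+1}2$ pairs have $z_a-z_b\in W$, which gives the stronger bound $\phi(1)\le w/(L+1)$. Hence the right side of~\eqref{eq:MRRSW} is at most $\xi/L-\Omega(1)$, which is less than $R_0(q)$.

The code therefore contains $L+1$ distinct words, namely zero and the columns of a matrix with row distribution close to $\tau$. Form a center by choosing at each coordinate a most frequent value, breaking ties at random. Up to translation, $\tau$ is symmetric in the $L+1$ indices, and $\E\,\scr(z)>\xi$. So each word agrees with the center on a fraction of coordinates tending to $(1+\E\,\scr(z))/(L+1)>1-\rho$.
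\end{proof}

\section{Matrices over Riemann--Roch Spaces}\label{sec:matrices}

This section proves the two moment estimates needed in Section~\ref{sec:main}. From now on,
\[
r:=2^{L+1}(L+2).
\]
The \emph{difference matrix} of messages $f_0,\dots,f_\ell$ is the $r\times\ell$ matrix $M$ with columns $f_a-f_0$. The ordinary coordinates contribute
\[
\scr_0(M):=\sum_{i=1}^{n_0}\scr\bigl(\lambda_i^{\top}M(P_i)\bigr)
\]
to the score of the list.

Let $T$ be a space of vectors of length $\ell$ over any field, and let $S\subseteq\{0,\dots,\ell\}$ be nonempty. We write $\rk_T(S)$ for the rank of the forms $z_a-z_b$, $a,b\in S$, restricted to $T$. We call $\rk_T$ the \emph{rank function} of $T$. If $U\subseteq F^\ell$ is the row space of $M$ over $F$, then $\rk_U(S)$ is the affine dimension of $\{f_a:a\in S\}\subseteq F^r$. The list is \emph{independent} if $\dim U=\ell$, and \emph{dependent} otherwise.

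Let $U\subseteq F^\ell$ have dimension $d\ge1$ and Pl\"ucker coordinates $(p_I)$. Let $D_U$ be the least divisor with all $p_I\in\cL(D_U)$. The \emph{height} of $U$ is $h(U):=\deg D_U\ge0$. The space $U$ is the generic fiber of a subbundle of $\cO^\ell$ of degree $-h(U)$. Its fiber $U(P)\subseteq\F_q^\ell$ at a rational place $P$ is the reduction of $U\cap\cO_P^\ell$, and has dimension $d$; compare~\cite[Section~4]{YZ}.

\begin{lemma}\label{lem:height}
Fix $1\le d\le\ell\le L$, and consider $d$-dimensional subspaces $U\subseteq F^\ell$.
\begin{enumerate}
\item At most $q^{2^L(h+\g+1)}$ of them have height $h$.
\item We have $\rk_{U(P)}=\rk_U$ for all but at most $2^{L+1}h(U)$ rational places $P$.
\item Let $T_i\subseteq U(P_i)$ have codimension $e_i$, and put $e=\sum_ie_i$. If
\[
V:=\{v\in U\cap\cL(kP_\infty)^\ell:\ v(P_i)\in T_i\text{ for all }i\}
\]
spans $U$ over $F$, then $\dim_{\F_q}V\le d(k+1)-h(U)-e$.
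\end{enumerate}
\end{lemma}

\begin{proof}
For part~1, multiply the Pl\"ucker coordinates by a nonzero element of $\cL((h+\g)P_\infty-D_U)$. They then lie in $\cL((h+\g)P_\infty)$, which has at most $q^{h+\g+1}$ elements. There are at most $2^L$ coordinates, and they determine $U$.

For part~2, note first that ranks cannot increase under reduction. Call $B$ a basis if $|B|=d+1$ and $\rk_U(B)=d$. For a basis $B\ni b$, the determinant on $U$ of the $d$ forms $z_a-z_b$, $a\in B\setminus\{b\}$, is nonzero. By the Cauchy--Binet formula it is an integer combination $p$ of the $p_I$. The same determinant vanishes on $U(P)$ only if $P$ is in the support of the effective divisor $(p)+D_U$, which has degree $h(U)$. There are at most $2^{L+1}$ bases. If all of them remain bases at $P$, then all affinely independent sets remain independent, and all ranks are preserved.

For part~3, $V$ is the space of global sections of a rank $d$ vector bundle $\mathcal E$ of degree $dk-h(U)-e$. Any $d$ sections that are independent over $F$ give an injection $\cO^d\to\mathcal E$. Its cokernel is a torsion sheaf of length $\deg\mathcal E$. Hence $\dim V\le d+\deg\mathcal E$.
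\end{proof}

A $d$-dimensional space over $\F_q$ has at most $q^{Le_i}$ subspaces of codimension $e_i$. Since $r\ge2L+3$, summing over all choices of $T_1,\dots,T_{n_0}$ gives
\begin{equation}\label{eq:sumT}
\sum_{(T_i)}q^{(L+1)e}\,q^{-(r-1)e}\le\Bigl(\sum_{j\ge0}q^{-j}\Bigr)^{n_0}\le(1+2/q)^{n_0}.
\end{equation}

\begin{lemma}\label{lem:moment}
Let $\ell\le L$, and let $\rk$ be a rank function on $\{0,\dots,\ell\}$ of total rank $d\ge1$. Let $\psi:\F_q^\ell\to[0,L]$ and $B\ge1$. Suppose that $\E_{z\in T}(q\theta)^{\psi(z)}\le B$ for every subspace $T\subseteq\F_q^\ell$ with rank function $\rk$. Then
\[
\E\sum_M(q\theta)^{\sum_i\psi(\lambda_i^{\top}M(P_i))}\le2q^{dK+2^L(\g+1)}\bigl((1+2/q)B\bigr)^{n_0},
\]
where $M$ ranges over the $r\times\ell$ matrices over $\cL(kP_\infty)$ whose row space has rank function $\rk$.
\end{lemma}

\begin{proof}
Group the matrices by their row space $U$, of height $h$, and by the row spaces $T_i\subseteq U(P_i)$ of the matrices $M(P_i)$. By Lemma~\ref{lem:height}(3), a group has at most $q^{dK-rh-re}$ members.

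For each member, the vectors $\lambda_i^{\top}M(P_i)$ are independent and uniform in the spaces $T_i$. By Lemma~\ref{lem:height}(2), $T_i$ has rank function $\rk$ for all but at most $2^{L+1}h+e$ indices $i$. An exceptional index contributes a factor of at most $(q\theta)^L\le q^{L+1}$. As $r-(L+1)2^{L+1}=2^{L+1}$, the group contributes at most
\[
B^{n_0}\,q^{dK}\,q^{-2^{L+1}h}\,q^{(L+1)e-re}.
\]
Sum over $(T_i)$ using~\eqref{eq:sumT}, and then over $U$ using Lemma~\ref{lem:height}(1).
\end{proof}

For independent lists we also need to account exactly for the special blocks. A \emph{labeling} $\sigma$ assigns a pattern $S_{j,c}\in\cS_L$ to the $c$-th coordinate of the $j$-th block, for all $j$ and $c$. Put $s(\sigma):=\sum_{j,c}s(S_{j,c})$. An $r\times L$ matrix $M$ \emph{satisfies} $\sigma$ if the $c$-th row of $M(Q_j)$ is constant on $S_{j,c}$ for all $j$ and $c$.

\begin{lemma}\label{lem:moment-special}
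Let $k'\ge(Lr+1)m+2\g$, and let $\sigma$ be a labeling. Then
\[
\E\sum_M(q\theta)^{\scr_0(M)}\le q^{Lr(k'+1)-s(\sigma)}\bigl((1+2/q)Z_L\bigr)^{n_0},
\]
where $M$ ranges over the $r\times L$ matrices over $\cL(k'P_\infty)$ that have rank $L$ and satisfy $\sigma$.
\end{lemma}

\begin{proof}
Group the matrices by the row spaces $T_i\subseteq\F_q^L$ of $M(P_i)$, of total codimension $e$. We claim that a group has at most
\[
q^{Lr(k'+1)-s(\sigma)-(r-1)e}
\]
members. If $e\ge Lrm$, then $e\ge s(\sigma)$, and the claim follows from Lemma~\ref{lem:height}(3) with $U=F^L$ and $k'$ in place of $k$.

If $e<Lrm$, the conditions on $M$ involve at most $e+m\le k'-2\g$ places. By Riemann--Roch, evaluation of $\cL(k'P_\infty)$ at these places is surjective. So the $re+s(\sigma)$ linear conditions on $M$ are independent, and the claim follows again.

By~\eqref{eq:mgf}, each member contributes at most $Z_L^{n_0}q^{(L+1)e}$ to the expectation. Now apply~\eqref{eq:sumT}.
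\end{proof}

\section{Rates above the random coding bound}\label{sec:main}

\begin{thm}\label{thm:main}
Let $L\ge2$ and $0<\rho<L/(L+1)$. Assume that
\begin{equation}\label{eq:range}
L=2\qquad\text{or}\qquad\xi\le\frac2{L+2}.
\end{equation}
There is a constant $c=c(\rho,L)>0$ such that the following holds for every sufficiently large prime power $q$ and all sufficiently large $n$.

Let $F/\F_q$ have more than $n$ rational places and genus $\g\le2q^{-1/3}n$. For suitable $k$ and $m$, with probability $1-e^{-\Omega_q(n)}$, the code of Definition~\ref{def:code} is $(\rho,L)$ average weight list decodable and has rate at least
\[
\Rr(q,\rho,L)+\frac c{\ln^2q}.
\]
\end{thm}

If $\rho\ge(L-1)/L$, then $\xi\le1/L\le2/(L+2)$. So~\eqref{eq:range} includes the intervals stated in the introduction.

We first fix the parameters. Define
\[
\gamma:=\frac{\min\{1,\theta^{Lr}\}}{Z_L^{\,r}},\qquad
\Delta:=\begin{cases}\ln Z_2-2\ln(1+\theta),&L=2,\\[1mm]
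\theta\Bigl(\dfrac1{Z_L}-\dfrac L{L+2}\Bigr),&L\ge3,\end{cases}
\qquad\eta:=\frac\Delta{2Lr}.
\]
Clearly $0<\gamma<1$. Also $\Delta>0$. For $L=2$ this holds because $Z_2=1+3\theta+\theta^2$. For $L\ge3$ it follows from~\eqref{eq:range} and
\[
\xi=\E_\mu\,s(S)>\mu(S\ne\emptyset)=1-1/Z_L.
\]
Let $m:=\lfloor\eta n/\ln q\rfloor$ and $n_0:=n-rm$. Let $k$ be the largest integer for which
\[
K=r(k+1)\le\Bigl(R_0(q)+\frac{\gamma\eta}{2L\ln^2q}\Bigr)n.
\]
By~\eqref{eq:R0}, this choice gives
\begin{equation}\label{eq:budget}
LK\ln q\le\xi n\ln(q\theta)-n\ln Z_L+\frac{\gamma\eta n}{2\ln q}.
\end{equation}
Note that $k=\Omega(n)$, while $m/n$ and $\g/n$ tend to zero as $q\to\infty$.

We treat independent lists in Section~\ref{subsec:indep} and dependent lists in Section~\ref{subsec:dep}, where we also complete the proof.

\subsection{Independent lists}\label{subsec:indep}

Call a block of a labeling \emph{full} if all its $r$ patterns are $\{0,\dots,L\}$, and \emph{empty} if all of them are $\emptyset$. A labeling is \emph{reduced} if it has no full block. The next lemma is the source of the improvement.

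\begin{lemma}\label{lem:twist}
Suppose that some independent list of $L+1$ messages has score at least $\xi n$. Then there are an integer $0\le a\le m$, a reduced labeling $\sigma$ with at least $a$ empty blocks, and an $r\times L$ matrix $M'$ over $\cL((k-a+\g)P_\infty)$ of rank $L$, such that $M'$ satisfies $\sigma$ and
\[
\scr_0(M')\ge\xi n-s(\sigma)-Lra.
\]
\end{lemma}

\begin{proof}
Let $M$ be the difference matrix of the list. Label each special coordinate by a largest level set, or by $\emptyset$ if all $L+1$ values are distinct. Let $A$ be the set of full blocks, and put $a=|A|$. Let $\sigma$ be the labeling obtained by making the blocks in $A$ empty. The score of the list is $\scr_0(M)+s(\sigma)+Lra$, and $M(Q_j)=0$ for $j\in A$.

The divisor $\sum_{j\in A}Q_j-(a-\g)P_\infty$ has degree $\g$, so its Riemann--Roch space contains a nonzero function $\varphi$. Put $M':=\varphi M$. This matrix has rank $L$, and its entries lie in $\cL((k-a+\g)P_\infty)$.

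At each ordinary place, and at each $Q_j$ with $j\notin A$, the function $\varphi$ is regular. There the value of $M'$ is a scalar multiple of the value of $M$. Hence $M'$ satisfies $\sigma$ and $\scr_0(M')\ge\scr_0(M)$.
\end{proof}

\begin{prop}\label{prop:indep}
With probability at least $1-e^{-\gamma\eta n/(3\ln q)}$, every independent list of $L+1$ messages has score less than $\xi n$.
\end{prop}

\begin{proof}
Fix $a$ and $\sigma$. Lemma~\ref{lem:moment-special} applies with $k'=k-a+\g\ge k-m$. By Markov's inequality, a matrix $M'$ as in Lemma~\ref{lem:twist} exists with probability at most
\begin{align*}
&(q\theta)^{-\xi n+s(\sigma)+Lra}\;q^{LK-Lra+Lr\g-s(\sigma)}\bigl((1+2/q)Z_L\bigr)^{n_0}\\
&\qquad=\theta^{s(\sigma)+Lra}\cdot(q\theta)^{-\xi n}\,q^{LK+Lr\g}\bigl((1+2/q)Z_L\bigr)^{n_0}.
\end{align*}
We now sum over $\sigma$. Since $\sigma$ has at least $a$ empty blocks, we may bound $\theta^{Lra}$ by one factor $\max\{1,\theta^{Lr}\}$ for each empty block. The sum then factors over the blocks.

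For one block, the sum of $\theta^{\sum_cs(S_{j,c})}$ over all labels is $Z_L^r$. We must remove the full label, of weight $\theta^{Lr}$, and raise the weight of the empty label from $1$ to $\max\{1,\theta^{Lr}\}$. This leaves
\[
Z_L^r-\theta^{Lr}-1+\max\{1,\theta^{Lr}\}=(1-\gamma)Z_L^r.
\]
Summing also over $a$, and using $n=n_0+rm$, we bound the failure probability by
\[
(m+1)\,(q\theta)^{-\xi n}\,q^{LK+Lr\g}\,Z_L^n\,(1+2/q)^n\,(1-\gamma)^m.
\]
By~\eqref{eq:budget}, the logarithm of this expression is at most
\[
\frac{\gamma\eta n}{2\ln q}-\gamma m+Lr\g\ln q+\frac{2n}q+\ln(m+1).
\]
Since $m=\lfloor\eta n/\ln q\rfloor$ and $\g\le2q^{-1/3}n$, this is at most $-\gamma\eta n/(3\ln q)$.
\end{proof}

\subsection{Dependent lists}\label{subsec:dep}

Consider a dependent list of distinct messages indexed by $X=\{0,\dots,\ell\}$, where $2\le\ell\le L$. Let $\rk$ be its rank function, and let $d=\rk(X)$, so that $1\le d<\ell$. A nonempty set $S\subseteq X$ is a \emph{flat} if adding any further element increases its rank. A \emph{line} is a flat of rank one. Every pair of elements lies in a unique line.

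For each $b\in X$, choose an affine basis $b_0=b,b_1,\dots,b_d$ of $X$, in a way that depends only on $\rk$. Let $X^b_j$ consist of the elements that lie in the affine span of $b_0,\dots,b_j$ but not in that of $b_0,\dots,b_{j-1}$. The \emph{layers} $X^b_0=\{b\},X^b_1,\dots,X^b_d$ partition $X$.

Let $\nu_b(S)$ be the number of these layers that meet $S$, minus one. Elements of distinct layers are affinely independent, so $\nu_b(S)\le\rk(S)$. Put
\[
\nu(S):=\frac1{\ell+1}\sum_{b\in X}\nu_b(S).
\]
Call a flat $S$ with $|S|\ge2$ \emph{tight} if $\nu(S)=\rk(S)$, and define
\[
Z^*:=1+\sum_{S\text{ tight}}\theta^{\rk(S)}.
\]

\begin{lemma}\label{lem:layers}
With $Z_0=1$, we have
\[
\ln Z^*+\frac1{\ell+1}\sum_{b\in X}\sum_{j=0}^d\ln Z_{|X^b_j|-1}\le\ln Z_\ell-\Delta.
\]
\end{lemma}

\begin{proof}
If $L=2$, then $X$ is a line with three elements. Here $Z^*=1+\theta$, and each layering has layers of sizes one and two. The left side is $2\ln(1+\theta)$, as required.

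Let $L\ge3$. Let $w$ be the number of pairs that lie within a layer, averaged over $b$. Let $D$ be $\binom{\ell+1}2$ minus the number of tight lines. Since $d<\ell$, every layering has a layer with at least two elements, so $w>0$.

We claim that $w\le\frac L{L+2}D$. It suffices to compare the contributions of a single line, say with $t\le L+1$ elements.
\begin{itemize}
\item A line that is not tight contributes $\binom t2$ to $D$. A pair $\{a,a'\}$ is separated by the layerings with $b=a$ and $b=a'$. So the line contributes at most $\frac{\ell-1}{\ell+1}\binom t2$ to $w$.
\item A tight line contributes $\binom t2-1$ to $D$. It meets exactly two layers of each layering. The lower layer contains only one of its elements, since two elements would span the line. So the line contributes $\binom{t-1}2=\frac{t-1}{t+1}\bigl(\binom t2-1\bigr)$ to $w$.
\end{itemize}
Both ratios are at most $L/(L+2)$, which proves the claim. In particular, the integer $D$ is at least one.

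A flat of rank $j$ is determined by $j+1$ of its elements, so there are at most $\binom{\ell+1}{j+1}$ such flats. Thus $Z^*\le Z_\ell-D\theta$. Since $Z_\ell\le Z_L$, we obtain
\[
\ln Z^*\le\ln Z_\ell-D\theta/Z_L.
\]
Next, a pattern $S$ on $t$ elements is determined by the $s(S)$ pairs joining its least element to the others. Hence $Z_{t-1}\le(1+\theta)^{\binom t2}$, and the averaged double sum is at most $w\theta$. The left side of the lemma is therefore at most
\[
\ln Z_\ell-D\theta\Bigl(\frac1{Z_L}-\frac L{L+2}\Bigr)\le\ln Z_\ell-\Delta.\qedhere
\]
\end{proof}

In the rest of this subsection, $o(1)$ denotes a quantity that depends only on $q,\rho,L$ and tends to zero as $q\to\infty$.

\begin{prop}\label{prop:dep}
With probability $1-O(e^{-n/q})$, the following holds for all $1\le\ell\le L$. The difference matrix $M$ of any $\ell+1$ distinct messages satisfies
\begin{equation}\label{eq:dep}
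\scr_0(M)\ln(q\theta)\le\ell K\ln q+n_0\ln Z_\ell+o(1)\,n.
\end{equation}
If the list is dependent, the right side can be decreased by $\Delta n_0$.
\end{prop}

\begin{proof}
We assign a function $\psi$ and a bound $B$ to each rank function of a list of distinct messages. For an independent list, take $\psi=\scr$ and $B=Z_\ell$, which is valid by~\eqref{eq:mgf}.

For a dependent list, let $\psi(z)$ be the maximum of $\nu(S)$ over the level sets $S$ of $z$. Suppose that $z$ is uniform in a space $T$ with rank function $\rk$. Every level set of $z$ is a flat, and $z$ is constant on a given flat $S$ with probability $q^{-\rk(S)}$. A flat with $|S|\ge2$ that is not tight has $\nu(S)\le\rk(S)-1/(L+1)$. Consequently,
\[
\E\,(q\theta)^{\psi(z)}\le1+\sum_{S\text{ flat},\ |S|\ge2}(q\theta)^{\nu(S)}q^{-\rk(S)}\le Z^*+O\bigl(q^{-1/(L+1)}\bigr).
\]
We take the last expression as $B$.

There are $O(1)$ rank functions. Apply Lemma~\ref{lem:moment} and Markov's inequality to each, and note that $\g\ln q\le o(1)\,n$. With probability $1-O(e^{-n/q})$, every list of affine dimension $d$ then satisfies
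\begin{equation}\label{eq:top}
\ln(q\theta)\sum_i\psi\bigl(\lambda_i^{\top}M(P_i)\bigr)\le dK\ln q+n_0\ln B+o(1)\,n.
\end{equation}
Assume that this holds. We argue by induction on $\ell$. For independent lists, which include all lists with $\ell=1$, the bound~\eqref{eq:top} is~\eqref{eq:dep}.

Let the list be dependent, and let $S$ be a largest level set of a tuple $z$. For every $b$,
\[
\scr(z)=|S|-1\le\nu_b(S)+\sum_j\scr\bigl(z|_{X^b_j}\bigr).
\]
Averaging over $b$ gives
\[
\scr(z)\le\psi(z)+\frac1{\ell+1}\sum_{b,j}\scr\bigl(z|_{X^b_j}\bigr).
\]
Sum this over the ordinary coordinates. Bound the first term by~\eqref{eq:top}. Each layer is a shorter list, so the induction hypothesis bounds its term; layers with one element contribute nothing. The total coefficient of $K\ln q$ is
\[
d+\frac1{\ell+1}\sum_{b,j}\bigl(|X^b_j|-1\bigr)=\ell.
\]
By Lemma~\ref{lem:layers}, the total coefficient of $n_0$ is at most $\ln Z_\ell-\Delta+o(1)$.
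\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the conclusions of Propositions~\ref{prop:indep} and~\ref{prop:dep}. Independent lists of $L+1$ messages then have score less than $\xi n$.

Consider a dependent list of $L+1$ distinct messages. The special coordinates contribute at most $Lrm$ to its score, and
\[
Lrm\ln(q\theta)\le(Lr\eta+o(1))\,n=(\Delta/2+o(1))\,n.
\]
Combining this with Proposition~\ref{prop:dep}, the bound~\eqref{eq:budget} and $n_0\ge(1-o(1))n$, we get
\[
\bigl(\scr_0(M)+Lrm\bigr)\ln(q\theta)\le\xi n\ln(q\theta)-(\Delta/2-o(1))\,n.
\]
For large $q$, this list also has score less than $\xi n$.

It follows that the encoding map is injective. Otherwise its kernel would contain $q>L$ messages, and any $L+1$ of them would have score $Ln>\xi n$. So the code is $(\rho,L)$ average weight list decodable, and its rate is at least
\[
\frac{K-r\g}n\ge R_0(q)+\frac{\gamma\eta}{2L\ln^2q}-O(q^{-1/3}).
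\]
By Proposition~\ref{prop:rand}, the theorem holds with $c=\gamma\eta/(4L)$.
\end{proof}

\subsection{List-decoding consequences}\label{subsec:consequences}

\begin{cor}[Linear codes above the random linear code threshold]\label{cor:linear}
Assume~\eqref{eq:range}, and let $q$ be a sufficiently large prime power that is not a prime. There are arbitrarily long linear $(\rho,L)$ average weight list decodable codes over $\F_q$ of rate at least $\Rr(q,\rho,L)+c/\ln^2q$. With probability tending to one, a random linear code of this rate is not even $(\rho,L)$ list decodable.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the function fields of Lemma~\ref{lem:towers}, with $n$ one less than the number of rational places. The last assertion follows from Propositions~\ref{prop:rand} and~\ref{prop:RLC}.
\end{proof}

\begin{cor}[All large alphabets]\label{cor:all}
Assume~\eqref{eq:range}. For every sufficiently large integer $q$, there are arbitrarily long $(\rho,L)$ average weight list decodable codes over an alphabet of size $q$ with rate at least $\Rr(q,\rho,L)+c/(2\ln^2q)$.
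\end{cor}

\begin{proof}
Let $q'$ be the least square of a prime with $q'\ge q$. The prime number theorem with its classical error term gives $q'/q=1+O(\ln^{-2}q)$. Take a code $\cC$ over $\F_{q'}$ from Corollary~\ref{cor:linear}, and fix $\Sigma\subseteq\F_{q'}$ of size $q$.

By averaging, some translate of $\cC$ has at least $|\cC|(q/q')^n$ words in $\Sigma^n$. These words form an average weight list decodable code, whose rate is smaller than that of $\cC$ by at most $O(\ln^{-3}q)$. The claim follows from $R_0(q')\ge R_0(q)$ and Proposition~\ref{prop:rand}.
\end{proof}

\begin{cor}[Every radius]
Let $\frac12\le\rho<1$, and let $L$ be the least integer with $\rho<L/(L+1)$. Then the random coding bound $\Rr(q,\rho,L)$ is not tight for any sufficiently large $q$.
\end{cor}

\begin{proof}
Here $L\ge2$ and $\rho\ge(L-1)/L$, so Corollary~\ref{cor:all} applies.
\end{proof}

We do not know whether condition~\eqref{eq:range} can be removed, or whether the gain can be raised to $\Omega(1/\log q)$. By~\cite{AGL}, it cannot be of larger order than that.

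\end{document}
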